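\documentclass[10pt, twoside]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\ZP}{\mathbb{Z}_{p}}
\newcommand{\QP}{\mathbb{Q}_{p}}
\newcommand{\FPB}{\overline{\mathbb{F}}_{p}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\KB}{\overline{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\Acr}{\mathbf{A}_{\mathrm{cris}}}
\newcommand{\Bcr}{\mathbf{B}_{\mathrm{cris}}}
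\newcommand{\Bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\Dch}{\check{\mathcal{D}}}

\begin{document}

\title{Fields of definition of crystalline representations in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to S$ be a smooth projective family over a smooth $W(\FPB)$-scheme. In this paper, we prove that a point of a given residue disc of $S$ has bounded degree over the field of definition of its $p$-adic Galois representation, unless it lies on a positive-dimensional subvariety of Shimura type. When $S$ is a curve, the bound is independent of the disc. We deduce that, away from such subvarieties, the crystalline period map has finite fibers over algebraic points on the entire residue disc, with no restriction on ramification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $p$ be any prime, let $W$ be the ring of Witt vectors of $k=\FPB$, and put $K=W[\frac1p]$. Fix a smooth separated $W$-scheme $S$ of finite type, a smooth projective morphism $f:X\to S$, and an integer $i\geq0$. A point $x\in S(\OO_{\KB})$ has a field of definition $K(x)$, and $V_x:=H^i_{\text{\'et}}(X_{x,\KB},\QP)$ is a crystalline representation of $G_{K(x)}$. This representation has a field of definition of its own: the smallest field $K(V_x)$ between $K$ and $K(x)$ to whose Galois group it extends as a crystalline representation. In this paper, we prove that for every $s\in S(k)$ there is a constant $c$ such that
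$$[K(x):K(V_x)]\leq c$$
for all $x$ that reduce to $s$ and lie on no positive-dimensional subvariety of Shimura type. If $S$ is a curve, one constant serves for all $s$. It follows that only finitely many such points of a residue disc share a given crystalline period.

The problem behind these statements is whether a $p$-adic period map that is locally finite is also finite-to-one on a whole residue disc. For points of bounded ramification this is elementary, as they lie in a closed polydisc; that is the setting in which Lawrence and Venkatesh~\cite{LV} use the period map. On the open disc the period map is given by unbounded functions, and finiteness can fail. For instance, the lifts of an ordinary elliptic curve whose Serre--Tate parameters are roots of unity all have the same period, and their degrees are unbounded. Our result says that every failure takes place on a subvariety of Shimura type.

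The earlier results that we know of depend on a group law. Coleman~\cite{Coleman} studied the common zeros of the $p$-adic abelian integrals on a curve of genus $g\geq2$ with good reduction over $K$, and showed that the torsion points on the curve are unramified when $p>2g$. Serban~\cite{Serban1,Serban2} and Berger~\cite{Berger} proved theorems of Manin--Mumford type for formal groups. Our problem is also a local $p$-adic counterpart of the Andr\'e--Pink conjecture on isogeny classes (see Orr~\cite{Orr}), placed in the generality of Klingler's conjectures for variations of Hodge structure~\cite{Klingler}. In the complex setting, Baldi, Klingler, and Ullmo~\cite{BKU} characterize variations of Shimura type by their having many correspondences. To our knowledge, neither the degree bound nor the finiteness of the fibers was known for general families, even for the Dwork pencil of quintic threefolds. We assume nothing about $p$, the Hodge numbers, or the Newton polygons.

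The Galois conjugates of $x$ over $K(V_x)$ correspond to lattices in a single representation, and if there are many conjugates, then many of the lattices are close to one another. On a Shimura variety such points lie on a Hecke correspondence, and playing Galois orbits against Hecke correspondences is the strategy of Edixhoven and Yafaev~\cite{EY}. The main difficulty is that a general family has no Hecke correspondences. We construct a substitute, which is subanalytic in the sense of Lipshitz and Robinson, by a descent on the denominators of solutions of a Frobenius equation. The substitute forces the image of the period map to contain an orbit of a one-parameter group, and the Ax--Schanuel theorem of~\cite{BCFN} then produces a subvariety of Shimura type.

The rest of the introduction collects background and notation. In Section~\ref{sec-lattices}, we find conjugate points between which parallel transport is bounded over $\Ainf$. Section~\ref{sec-frob} shows that a bound of this kind spreads to a tube, and Section~\ref{sec-corr} uses this to construct the correspondences. In Section~\ref{sec-exc}, we bound the degree outside an exceptional set and locate that set. The main theorem and its consequences are in Section~\ref{sec-main}.

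\subsection{Review of period maps and subanalytic sets}
Here we state the results that we take from the literature. We write $C$ for the completion of $\KB$ and $v$ for its valuation, with $v(p)=1$.

\subsubsection{Period rings}\label{sss-rings}
Let $\Ainf=W(\OO_{C^\flat})$, with its map $\theta:\Ainf\to\OO_C$, and let $v^\flat$ be the valuation of $C^\flat$. For real $\lambda\geq1$, the formula
$$v_\lambda\Big(\sum p^m[y_m]\Big):=\min_m\,\big(m+\lambda v^\flat(y_m)\big)$$
defines a valuation on $\Ainf[\frac1p]$ by \cite[\S1.4]{FF}. Clearly $v_\lambda\geq v_1$. We write $v$ for $v_1$, and $\Omega$ for the completion of the fraction field of $\Ainf$ with respect to $v$. The group $G_K$ acts on $\Omega$ by isometries. We have $v\geq1$ on $\ker\theta$, and Fontaine's element $\mathbf{t}$ has valuation $\frac{p}{p-1}$. Hence there is an equivariant homomorphism $\Bcr\to\Omega$ such that $v\geq0$ on $\Acr$.

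Let $V$ be a crystalline representation of an open subgroup of $G_K$. As $k$ is algebraically closed, $D=\mathrm{D_{cris}}(V)$ is a $K$-vector space, and
\begin{equation}\label{eq-V}
V=(D\otimes_K\Bcr)^{\varphi=1}\cap\Fil^0(D\otimes_K\Bdr).
\end{equation}
Let $K(V)$ be the field of definition of the filtration on $D\otimes_K\KB$. The right side of (\ref{eq-V}) is stable under $G_{K(V)}$, so $V$ extends to a crystalline representation of that group. Conversely, if $V$ extends to a crystalline representation of $G_L$, then the filtration is defined over $L$. Thus $K(V)$ is the field described above.

\subsubsection{Period maps}
We cover the $p$-adic completion of $S$ by finitely many connected charts $\Spf A$, with $A$ \'etale over $W\langle u_1^{\pm1},\dots,u_n^{\pm1}\rangle$. Let $\phi$ be the Frobenius lift on $A$ with $\phi(u_j)=u_j^p$. The $i$-th de Rham cohomology of the family is a projective $A[\frac1p]$-module $H$. It carries the Hodge filtration, and it is a convergent $F$-isocrystal~\cite{Ogus}. The relative crystalline comparison theorem (\cite{Faltings}, \cite[Theorem~1.3]{TT}) gives an isomorphism
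\begin{equation}\label{eq-comp}
R^if_*\ZP\otimes\OO\mathbb{B}_{\mathrm{cris}}\simeq H\otimes\OO\mathbb{B}_{\mathrm{cris}}
\end{equation}
on the pro-\'etale site of the generic fiber, compatible with connection, Frobenius, and filtration.

Since $A$ is regular, we may take the charts so small that $H$ is stably free. Adding a trivial summand to both sides of (\ref{eq-comp}) affects none of our statements, so we assume that $H$ is free of rank $r$ and fix a basis.

Let $U:=\mathrm{Hom}_W(A,\OO_C)$. A \emph{residue disc} $\DD\subset U$ is the set of points with a given reduction $s$. It is the open unit polydisc in the coordinates $t_j=u_j-[u_j(s)]$, and it is stable under $G_K$. The horizontal sections of $H$ on $\DD$ form a $K$-vector space $D$ of dimension $r$. After choosing a basis of $D$, we get an invertible matrix $Y$ of $K$-analytic functions on $\DD$ which gives the identifications $Y(x):H_x\simeq D\otimes C$. The \emph{period map} and the \emph{parallel transport} are
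$$\pi(x):=Y(x)\Fil_x,\qquad\tau(x,x'):=Y(x)^{-1}Y(x').$$
We use two properties of $\tau$.
\begin{itemize}
\item We have $\tau(x,x')=\sum_j\tau_j(x)\big(u(x')-u(x)\big)^j$ with $\tau_j\in\mathrm{M}_r(A[\frac1p])$. For every $\epsilon>0$, there is an integer $c(\epsilon)$ such that
\begin{equation}\label{eq-conv}
v(\tau_j)+\epsilon|j|\geq-c(\epsilon)\quad\text{for all }j,
\end{equation}
where $v$ is the $p$-adic valuation of $A[\frac1p]$.
\item If $\Phi\in\GL_r(A[\frac1p])$ is the matrix of Frobenius and $\Phi_1,\Phi_2$ are its two pullbacks to $\DD\times\DD$, then
\begin{equation}\label{eq-frob}
\tau=\Phi_1\,\phi(\tau)\,\Phi_2^{-1}.
\end{equation}
\end{itemize}

\subsubsection{Subanalytic sets}
We use subanalytic sets over $C$ in the sense of Lipshitz and Robinson \cite{Lipshitz,LR-rings}; a summary is in \cite[\S2]{Oswal}. They have the following properties.
\begin{description}
\item[S1] They include the semialgebraic sets and the graphs of the series in $W\langle\xi_1,\dots,\xi_l\rangle[[t_1,\dots,t_d]]$, evaluated where $v(\xi_j)\geq0$ and $v(t_j)>0$. A set defined from subanalytic sets by a first order formula is subanalytic.
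\item[S2] A subanalytic set is a finite disjoint union of subanalytic sets that are analytic submanifolds. Its dimension, the largest dimension of these strata, is also the largest $d$ for which some coordinate projection to $C^d$ has an interior point. A set of dimension $0$ is finite~\cite{LR-dim}.
\item[S3] In a subanalytic family of sets, the finite members have bounded cardinality~\cite{LR-fibers}.
\end{description}

\subsubsection{Subvarieties of Shimura type}\label{sss-shimura}
Fix an isomorphism $C\simeq\CC$. Let $S'\subset S_\CC$ be an irreducible closed subvariety, and let $G$ be the connected algebraic monodromy group of $R^if_*\mathbb{Q}$ on its smooth locus. Then $G$ is semisimple and normal in the generic derived Mumford--Tate group of $S'$, and a local period map of $S'$ takes values in one $G(\CC)$-orbit $\Dch$ of flags~\cite{Andre}. We say that $S'$ is \emph{of Shimura type} if this map has generic rank $\dim\Dch$. In other words, the period map of $S'$ dominates a quotient of a Hermitian symmetric domain, which may be a point. We write $\mathrm{Sh}$ for the union of the positive-dimensional subvarieties of Shimura type.

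\subsection{Notation}
We put $\delta(x):=[K(x):K(V_x)]$. The valuation of a vector or a matrix is the minimum over its entries. For a multi-index $j$, we write $\partial^{[j]}=\partial^j/j!$ for the Hasse derivative. A \emph{lift} of $x\in U$ is a $W$-algebra map $a:A\to\Ainf$ with $\theta\circ a=x$. It is an $\Omega$-valued point of the residue disc of $x$, so analytic functions on that disc can be evaluated at it. We work in one chart until Section~\ref{sec-main}.

\section{Galois conjugates of stable lattices}\label{sec-lattices}
In this section, we show that a point with large $\delta(x)$ has many conjugates between which $\tau$ is bounded. For an integer $b\geq0$, we call two points $x,x'$ of one residue disc \emph{$b$-linked} if they have lifts $a,a'$ with $v(\tau(a,a'))\geq-b$. This relation is preserved by $G_K$.

\begin{lemm}\label{lem-comp}
There is an integer $c_0\geq0$, depending only on the chart, with the following property. Let $x$ be an algebraic point of a residue disc. Then $\mathrm{D_{cris}}(V_x)$ is $D$ with the filtration $\pi(x)$. Moreover, there are a lift $a$ of $x$ and a basis of a $G_{K(x)}$-stable lattice in $V_x\subset D\otimes\Bcr$ whose matrix $\Pi$ satisfies
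$$\Pi=Y(a)M,\qquad v(M)\geq-c_0,\qquad v(M^{-1})\geq-c_0.$$
\end{lemm}

\begin{proof}
Let $\mathrm{Spa}(A_\infty[\frac1p],A_\infty)$ be the completed universal pro-finite-\'etale cover of the generic fiber of $\Spf A$. It is affinoid perfectoid, and on it the local system modulo torsion is a constant lattice $T$. Choose systems $u_j^\flat$ of $p$-power roots of the $u_j$. The sections of $\OO\mathbb{B}_{\mathrm{cris}}$ on the cover are obtained by inverting $p\mathbf{t}$ in the completed divided power polynomial ring over $\Acr(A_\infty)$ in the variables $u_j-[u_j^\flat]$. Setting these variables equal to zero in (\ref{eq-comp}), which amounts to taking horizontal sections, we get
$$T\otimes\Bcr(A_\infty)\simeq H\otimes_A\Bcr(A_\infty).$$
For some $l$, the matrix of this isomorphism and its inverse have entries in $(p\mathbf{t})^{-l}\Acr(A_\infty)$.

Extend $x$ to a map $A_\infty\to\OO_C$. This gives a lift $a$ of $x$ and an isomorphism $V_x\otimes\Bcr\simeq H\otimes_{A,a}\Bcr$. Its matrix $M$ and the inverse of $M$ have entries in $(p\mathbf{t})^{-l}\Acr$, so we can take any $c_0\geq l\,v(p\mathbf{t})$. A power of each $t_j(a)$ lies in $p\Acr$, so $Y(a)$ converges in $\Bcr^+$. It identifies $H\otimes_{A,a}\Bcr$ with $D\otimes\Bcr$, compatibly with Frobenius and with $G_{K(x)}$. Over $\Bdr^+$ we have $Y(a)=Y(x)\tau(x,a)$, and $\tau(x,a)$ is a filtered isomorphism by Griffiths transversality. Hence the filtration induced on $D\otimes\KB$ is $\pi(x)$.
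\end{proof}

In particular, $K(V_x)$ is the field of definition of $\pi(x)$. The orbit
$$O(x):=G_{K(V_x)}\cdot x$$
therefore consists of $\delta(x)$ points of one fiber of $\pi$.

\begin{lemm}\label{lem-root}
Let $g\in\GL_r(\QP)$ lie in $1+p^2\End(\Lambda)$ for some lattice $\Lambda\subset\QP^r$. If $g^{p^h}\in\GL_r(\ZP)$, then $v(g)\geq-(h+2)(r-1)$.
\end{lemm}

\begin{proof}
The matrix $E=g^{p^h}-1$ lies in $p^{h+2}\End(\Lambda)$, so the characteristic polynomial of $p^{-h-2}E$ is integral. It also lies in $\mathrm{M}_r(\ZP)$. The Cayley--Hamilton theorem then gives $v(E^j)\geq(h+2)(j-r+1)$ for all $j\geq0$. Now $g=\sum_j\binom{p^{-h}}{j}E^j$, and the $j$-th binomial coefficient has valuation at least $-(h+1)j$.
\end{proof}

\begin{prop}\label{prop-linked}
For every $m\geq1$ there is an integer $b$ such that, whenever $\delta(x)\geq mp^{2r^2}$, the orbit $O(x)$ contains $m$ points that are pairwise $b$-linked.
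\end{prop}

\begin{proof}
Let $\Gamma=G_{K(V_x)}$, and take $a,\Pi,M$ from Lemma~\ref{lem-comp}. Since $\Gamma$ preserves (\ref{eq-V}), we have $\sigma(\Pi)=\Pi\rho(\sigma)$ for a continuous representation $\rho:\Gamma\to\GL_r(\QP)$. The stabilizer of $x$ maps into $\GL_r(\ZP)$. Choose a $\Gamma$-stable lattice $\Lambda$, let $\Gamma'$ be the kernel of the action on $\Lambda/p^2\Lambda$, and let $\Gamma'_x$ be the stabilizer of $x$ in $\Gamma'$. Then $\rho(\Gamma')$ is a pro-$p$ group, and $|\Gamma'x|\geq m$.

Fix $h$ with $p^h\geq m$. If $[\rho(\Gamma'):\rho(\Gamma'_x)]\leq p^h$, let $\Delta=\Gamma'$. Otherwise some subgroup of $\rho(\Gamma')$ contains $\rho(\Gamma'_x)$ with index exactly $p^h$, and we let $\Delta$ be its preimage in $\Gamma'$. In both cases $|\Delta x|\geq m$, and $\rho(\sigma)^{p^h}\in\rho(\Gamma'_x)$ for all $\sigma\in\Delta$. For $\sigma,\sigma'\in\Delta$, the relation $Y(a)=\Pi M^{-1}$ gives
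$$\tau(\sigma a,\sigma'a)=\sigma(M)\,\rho(\sigma^{-1}\sigma')\,\sigma'(M)^{-1}.$$
By Lemma~\ref{lem-root}, we can take $b=2c_0+(h+2)(r-1)$.
\end{proof}

\section{Bounded solutions of Frobenius equations}\label{sec-frob}
In this section, we prove that a solution of a Frobenius equation which is bounded near a set of $\Ainf$-valued points is bounded on a tube containing their images under $\theta$.

Let $R=W[[t_1,\dots,t_d]]$, with maximal ideal $\mfm$ and a Frobenius lift $\phi$. Let $\OO$ be the Fr\'echet algebra of $K$-analytic functions on the open unit polydisc; $\phi$ extends continuously to it. Fix an integer $w\geq0$, and choose $\epsilon>0$ so small that
$$\kappa:=1-dp\epsilon\quad\text{satisfies}\quad\kappa\geq\tfrac12\ \text{ and }\ p\kappa^w>1.$$
Let $B$ be a nonempty set of local $W$-algebra maps $R\to\Ainf$. For $g\in\OO$ we put
$$\mu_B(g):=\inf_{a\in B}\,\inf_j\,\big(v((\partial^{[j]}g)(a))+\epsilon|j|\big).$$
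The inner infimum is the Gauss valuation of $g$ on the polydisc of radius $|p|^\epsilon$ around $a$. We define an ideal and its tube by
$$\mfa(B):=\{g\in R\mid\mu_B(g)\geq1\},\qquad
\mathcal{T}(B):=\{z\in\mfm_C^d\mid v(g(z))\geq1\text{ for all }g\in\mfa(B)\}.$$
The ideal contains $p$. An element of $\Ainf$ of valuation at least $1$ is mapped by $\theta$ into $p\OO_C$, so $\mathcal{T}(B)$ contains $\theta\circ a$ for every $a\in B$.

The first lemma extracts $q$-th roots modulo $p$, in the manner of the comparison of symbolic and ordinary powers in~\cite{HH}. What matters is that its constants do not depend on $B$.

\begin{lemm}\label{lem-power}
Let $B$ be finite, $g\in R$, and $m\geq1$. If $\kappa^m\mu_B(g)\geq(2p+1)m$, then $g\in\mfa(B)^m$.
\end{lemm}

\begin{proof}
We drop $B$ from the notation. Define $\bar\mu$ on $R/p$ by the same formula as $\mu$, using the reductions $R/p\to\OO_{C^\flat}$ of the maps $a$ and the valuation $v^\flat$. From the definition of $v$ we get
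\begin{equation}\label{eq-mubar}
\min\{1,\bar\mu(\bar g)\}\leq\mu(g)\leq\bar\mu(\bar g)\qquad(g\in R).
\end{equation}

We claim that if $\mu(g)\geq\lambda\geq2pm$, then $g=g_0+pg_1$ with $g_0\in\mfa^m$, $g_1\in R$, and $\mu(g_1)\geq\kappa\lambda-1$. Let $q$ be the power of $p$ with $\lambda\leq q<p\lambda$, and write $\bar g=\sum_jt^jh_j^q$, where $j$ runs over $\{0,\dots,q-1\}^d$. For $l$ in the same range,
$$\partial^{[l]}\bar g=\sum_{j\geq l}\binom jl t^{j-l}h_j^q.$$
This system is unitriangular, so each $h_j^q$ is a $k[t]$-linear combination of the $\partial^{[l]}\bar g$. Since $\bar\mu(\partial^{[l]}\bar g)\geq\bar\mu(\bar g)-\epsilon|l|$, we obtain
$$q\,\bar\mu(h_j)\geq\lambda-dq\epsilon\geq\kappa\lambda.$$
We have $\frac1{2p}\leq\frac{\kappa\lambda}q\leq1$. By (\ref{eq-mubar}), any lift $\tilde h_j\in R$ of $h_j$ has $\mu(\tilde h_j)\geq\kappa\lambda/q$, and so $\tilde h_j^{2p}\in\mfa$. As $q\geq2pm$, the element $g_0=\sum_jt^j\tilde h_j^q$ lies in $\mfa^m$. It is congruent to $g$ modulo $p$, and $\mu(g_0)\geq\kappa\lambda$. This proves the claim.

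Start with $\lambda_0=(2p+1)m\kappa^{-m}$ and put $\lambda_{l+1}=\kappa\lambda_l-1$. Then $\lambda_l\geq\kappa^l\lambda_0-l\geq2pm$ for $l\leq m$, so the claim can be applied $m$ times. It gives $g\in\mfa^m+p^mR=\mfa^m$.
\end{proof}

\begin{prop}\label{prop-tube}
Let $\alpha$ be a column vector over $\OO$ with $\alpha=\Psi\phi(\alpha)$, where $p^w\Psi$ is a matrix over $R$. Let $B$ be any nonempty set as above with $\mu_B(\alpha)>-\infty$. Then $\alpha$ is bounded on $\mathcal{T}(B)$, and its graph over $\mathcal{T}(B)$ is subanalytic.
\end{prop}

\begin{proof}
Take an integer $b$ with $\mu_B(\alpha)\geq-b$. Since $p\kappa^w>1$, we can choose $e$ so that $Q=p^e$ and $m=ew+1$ satisfy
\begin{equation}\label{eq-choice}
\kappa^m(Q-1)\geq(2p+1)m.
\end{equation}
We show that $v(\alpha(z))\geq-b-Q$ for all $z\in\mathcal{T}(B)$.

Suppose first that $B$ is finite. Then $\mfa=\mfa(B)$ contains $\mfm^L$ for some $L$. Let $P$ be the closure in $\OO$ of the ring $R[\mfa/p]$. It contains every series $\sum c_jt^j\in\OO$ with $v(c_j)+|j|/L\geq0$ for all $j$. So $P$ is an open subring, and $\OO=P[\frac1p]$. The elements of $P$ have $\mu_B\geq0$, and they take integral values on $\mathcal{T}(B)$. For $g\in\mfa$ we have $\phi^e(g)\equiv g^Q$ modulo $pR$, whence $\phi^e(g/p)\in R+p^{Q-1}P$. The ring $R+p^{Q-1}P$ is open and therefore closed. Thus
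\begin{equation}\label{eq-contract}
\phi^e(P)\subset R+p^{Q-1}P.
\end{equation}

Suppose that $\beta=p^\nu\alpha$ has entries in $P$, where $\nu>b+Q$. Iterating the equation $e$ times and using (\ref{eq-contract}), we get
$$p^{ew}\beta=g+p^{Q-1}h$$
with $g$ a vector over $R$ and $h$ a vector over $P$. Since $\mu_B(\beta)\geq Q$, we have $\mu_B(g)\geq Q-1$. By (\ref{eq-choice}) and Lemma~\ref{lem-power}, the entries of $g$ lie in $\mfa^m\subset p^mP$. Also $Q-1\geq m=ew+1$, so $p^{\nu-1}\alpha$ has entries in $P$. Descending from a large $\nu$, we find that $p^{b+Q}\alpha$ has entries in $P$. This gives the bound.

Now let $B$ be arbitrary and $z\in\mathcal{T}(B)$. Choose $L$ such that $v(g(z))\geq1$ for all $g\in\mfm^L$. The ideals $\mfa(B')$, for finite $B'\subset B$, form a downward directed family with intersection $\mfa(B)$. By Chevalley's lemma for the complete local ring $R/\mfa(B)$, one of them is contained in $\mfa(B)+\mfm^L$. Then $z\in\mathcal{T}(B')$, and the finite case applies.

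Finally, let $g_1,\dots,g_l$ generate $\mfa(B)$. The tube $\mathcal{T}(B)$ is the set of $C$-points of the generic fiber of $\Spf E$, where
$$E=W\langle\xi_1,\dots,\xi_l\rangle[[t_1,\dots,t_d]]/(p\xi_j-g_j)_j.$$
By \cite[Theorem~7.4.1]{deJong}, a normal flat $W$-algebra that is formally of finite type is the ring of analytic functions bounded by $1$ on its generic fiber. The ring $E$ is excellent, and $E[\frac1p]$ is regular because the generic fiber is open in the polydisc. Applying the theorem to the normalization of $E$ in $E[\frac1p]$, we see that the entries of $\alpha$ come from $E[\frac1p]$. The graph is then subanalytic by \textbf{S1}.
\end{proof}

\section{Subanalytic correspondences}\label{sec-corr}
In this section, we construct our substitute for Hecke correspondences. From here on, $\mathcal{U}$ denotes either one residue disc or, when $n=1$, the whole of $U$.

\begin{prop}\label{prop-corr}
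For every $b$ there is a subanalytic set $\mathcal{R}_b\subset\mathcal{U}\times\mathcal{U}$ such that
\begin{enumerate}
\item if $(x,x')\in\mathcal{R}_b$, then $x,x'$ lie in one residue disc and $\pi(x)=\pi(x')$;
\item if $x,x'\in\mathcal{U}$ are $b$-linked and $\pi(x)=\pi(x')$, then $(x,x')\in\mathcal{R}_b$.
\end{enumerate}
\end{prop}

\begin{proof}
The equality $\pi(x)=\pi(x')$ means that $\tau(x,x')\Fil_{x'}=\Fil_x$. So it suffices to find a set of pairs which contains all $b$-linked pairs and over which the graph of $\tau$ is subanalytic.

Let $\mathcal{U}$ be a residue disc. We apply Section~\ref{sec-frob} to $\mathcal{U}\times\mathcal{U}$, so that $d=2n$. By (\ref{eq-frob}), the vector of entries of $\tau$ satisfies an equation as in Proposition~\ref{prop-tube} for some $w$. Let $B$ be the set of all pairs of lifts $(a,a')$ with $v(\tau(a,a'))\geq-b$. The identity
$$\tau(a+z,a'+z')=\tau(a+z,a)\,\tau(a,a')\,\tau(a',a'+z')$$
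and (\ref{eq-conv}) give $\mu_B(\tau)\geq-b-2c(\epsilon)$. Hence $\mathcal{T}(B)$ is a set of the required kind.

Now let $n=1$ and $\mathcal{U}=U$. If the $v(\tau_j)$ are bounded below, then $\tau$ has entries in $A[[z]][\frac1p]$, and its whole graph is subanalytic. Otherwise there are an irrational $\eta\in(0,1)$ and an entry $\sum_jc_jz^j$ of $\tau$ such that
$$\min_j\,\big(v(c_j)+j\eta\big)<-b.$$
The minimum is attained at a unique index $j_0$. Let $F$ be the finite set of zeros of $p^{-v(c_{j_0})}c_{j_0}$ on the special fiber.

Consider $b$-linked points $x,x'$ whose reduction is not in $F$. Let $a,a'$ be lifts with $v(\tau(a,a'))\geq-b$, and put $z=u(a')-u(a)$. We claim that $v(\theta(z))>\eta$. If not, then $v^\flat(z\bmod p)=v(\theta(z))$ lies in $(0,\eta]$, so $v_\lambda(z)=\eta$ for some $\lambda\geq1$. For large $J$, the sum $y=\sum_{j\leq J}c_j(a)z^j\in\Ainf[\frac1p]$ has $v(y)\geq-b$. But $p^{-v(c_{j_0})}c_{j_0}(a)$ is a unit, so the term of index $j_0$ has strictly smaller $v_\lambda$ than every other term. Hence $v_\lambda(y)<-b$, contradicting $v_\lambda\geq v$.

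Choose a rational $\eta'\in(0,\eta)$. By (\ref{eq-conv}) and \textbf{S1}, the graph of $\tau$ is subanalytic over the set of pairs in one residue disc with $v(u(x')-u(x))\geq\eta'$. We take the union of this set with the tubes found above for the finitely many discs over $F$.
\end{proof}

\section{Exceptional points}\label{sec-exc}
We call $x\in U$ \emph{exceptional} if there are a nonconstant formal curve $\gamma:\Spf C[[s]]\to S_C$ centered at $x$ and an $N\in\End(D\otimes C)$ such that
\begin{equation}\label{eq-exc}
\pi(\gamma(s))=\exp(sN)\,\pi(x).
\end{equation}
We allow $N=0$, so a point that is not isolated in its fiber is exceptional. The notion is preserved by $G_K$. In this section, we bound $\delta$ on the other points, and we prove that exceptional points lie in $\mathrm{Sh}$.

\subsection{Points of large degree}
For $x'$ in the residue disc of $x$ with $v(u(x')-u(x))\geq1$, we put
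$$\pi_x(x'):=\tau(x,x')\Fil_{x'}=Y(x)^{-1}\pi(x').$$
This flag in $C^r$ is a subanalytic function of the pair $(x,x')$, by (\ref{eq-conv}).

Let $Z\subset\mathcal{U}$ be a subanalytic manifold of pure dimension on which $\pi$ is an immersion. For $x\in Z$, let $\mathcal{N}_x$ be the image under $\pi_x$ of the germ of $Z$ at $x$. It is a germ of a submanifold of the flag variety. We write $x\approx x'$ if $g\mathcal{N}_x=\mathcal{N}_{x'}$ for some $g\in\GL_r(C)$. This equality says that $g\Fil_x=\Fil_{x'}$ and that the image under $\pi_{x'}$ of each small ball of $Z$ around $x'$ contains the image under $g\pi_x$ of some ball of $Z$ around $x$. It is thus a first order condition on $(x,x',g)$, and $\approx$ is a subanalytic equivalence relation.

\begin{lemm}\label{lem-class}
If the class of $x\in Z$ under $\approx$ is infinite, then $x$ is exceptional.
\end{lemm}

\begin{proof}
Stratify the subanalytic set $\{(x',g)\mid g\mathcal{N}_x=\mathcal{N}_{x'}\}$. If the projection to $Z$ were locally constant on every stratum, its image would be countable, since $C$ is separable, and hence finite by \textbf{S2}. So the projection has nonzero differential at some point of some stratum. We thus find a germ of an analytic curve $(x(s),g(s))$ in this set such that $x(s)$ has nonzero derivative at $s=0$. Put $x_0=x(0)$ and
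$$h(s):=\tau(x_0,x(s))\,g(s)\,g(0)^{-1}.$$

Let $\mathcal{N}$ be a small representative of $\mathcal{N}_{x_0}$. Then $h(0)=1$, and $h(s)$ carries the germ of $\mathcal{N}$ at $\Fil_{x_0}$ to its germ at $\pi_{x_0}(x(s))$. Let $\iota(y)$ be a local parametrization of $\mathcal{N}$ with $\iota(0)=\Fil_{x_0}$, and let $\psi$ be any local equation of $\mathcal{N}$. On a small polydisc, $\psi(h(s)\iota(y))$ is a convergent power series in $(s,y)$. For each small $s$ it vanishes near $y=0$, so it is zero. Therefore the vector field induced by $N=h'(0)$ is tangent to $\mathcal{N}$. It does not vanish at $\Fil_{x_0}$, because $\pi$ is an immersion on $Z$. Its integral curve $\exp(sN)\Fil_{x_0}$ is then a nonconstant formal curve in $\mathcal{N}$. Applying $Y(x)g(0)^{-1}$ and pulling back to $Z$ gives a curve as in (\ref{eq-exc}).
\end{proof}

\begin{lemm}\label{lem-generic}
For every $b$ there is a subanalytic set $Z'\subset Z$ with $\dim Z'<\dim Z$ such that $x\approx x'$ whenever $x\in Z\setminus Z'$, $x'\in Z$, and $(x,x')\in\mathcal{R}_b$.
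\end{lemm}

\begin{proof}
Let $\Sigma$ be the set of pairs in $\mathcal{R}_b\cap(Z\times Z)$ that are not equivalent, and let $Z'$ be its first projection. It suffices to prove that $\dim\Sigma<\dim Z$. Suppose that $(x,x')$ lies on a stratum of $\Sigma$ of dimension at least $\dim Z$. The map $\pi$ embeds small neighborhoods of $x$ and $x'$ in $Z$ as two submanifolds of the flag variety. By Proposition~\ref{prop-corr}(1), a neighborhood of $(x,x')$ in the stratum embeds into both of them, with the same image. For reasons of dimension this image is open in both. Hence $Y(x)\mathcal{N}_x=Y(x')\mathcal{N}_{x'}$, so $x\approx x'$, a contradiction.
\end{proof}

\begin{prop}\label{prop-bound}
The function $\delta$ is bounded on the algebraic points of $\mathcal{U}$ that are not exceptional.
\end{prop}

\begin{proof}
Suppose that $x_1,x_2,\dots$ are such points with $\delta(x_l)\to\infty$, and write $O_l=O(x_l)$. No point of $O_l$ is exceptional. For $Z\subset\mathcal{U}$ put
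$$\mathrm{dens}(Z):=\limsup_{l\to\infty}\frac{|Z\cap O_l|}{|O_l|}.$$
This function is subadditive and vanishes on finite sets. The set $\mathcal{U}_0$ of points that are isolated in their fibers is subanalytic, as it can be defined in terms of the maps $\pi_x$, and it has density $1$.

Among the subanalytic subsets of $\mathcal{U}_0$ of positive density, choose $Z$ of least dimension $d$. Then $d\geq1$, and subanalytic subsets of $Z$ of smaller dimension have density $0$. By \textbf{S2}, we may assume that $Z$ is a manifold of dimension $d$. The locus where $\pi|_Z$ is not an immersion is closed and subanalytic. It has no interior point, by the constant rank theorem and the discreteness of the fibers. After removing it, we may assume that $\pi$ is an immersion on $Z$.

By \textbf{S3}, the finite classes of $\approx$ have at most $m_0$ elements, for some $m_0$. Choose $m$ with $m\cdot\mathrm{dens}(Z)>m_0$. Take $b$ from Proposition~\ref{prop-linked} and then $Z'$ from Lemma~\ref{lem-generic}. Since $\mathrm{dens}(Z')=0$, there is an $l$ with
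$$|O_l|\geq mp^{2r^2}\quad\text{and}\quad|(Z\setminus Z')\cap O_l|>\frac{m_0}{m}\,|O_l|.$$
The orbit $O_l$ contains a set of $m$ pairwise $b$-linked points. The group $G_{K(V_{x_l})}$ acts transitively on $O_l$, so by averaging, some translate of this set has more than $m_0$ points in $Z\setminus Z'$. These points are again pairwise $b$-linked, and they have the same period. By Proposition~\ref{prop-corr}(2) and Lemma~\ref{lem-generic}, they lie in one class of $\approx$. That class must be infinite, so they are exceptional by Lemma~\ref{lem-class}. This is a contradiction.
\end{proof}

\subsection{Location of the exceptional points}
The Taylor series of $\pi_x$ at $x$ is determined by the algebraic Gauss--Manin connection and the Hodge filtration. Under $C\simeq\CC$ it is the Taylor series of the complex local period map, so (\ref{eq-exc}) can be read over $\CC$.

We use the following case of the Ax--Schanuel theorem \cite[Theorem~A]{BCFN}. Consider a flat principal $\mathcal{G}$-connection with Galois group $\mathcal{G}$ on a smooth irreducible complex variety. Assume that $\mathcal{G}$ is \emph{sparse}, that is, no proper Lie subalgebra is Zariski dense. If an analytic curve is Zariski dense in the base, then the Zariski closure of a horizontal lift of it has dimension at least $\dim\mathcal{G}+1$.

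\begin{prop}\label{prop-shimura}
Every exceptional point lies in $\mathrm{Sh}$.
\end{prop}

\begin{proof}
We work over $\CC$, with $x,\gamma,N$ as in (\ref{eq-exc}). The fibers of the period map are algebraic by~\cite{CDK}. So if $x$ is not isolated in its fiber, it lies on a positive-dimensional subvariety with constant period map, and we are done.

Otherwise $\pi$ is finite at $x$. The coordinates of $\gamma$ are then integral over the ring of convergent series in $s$, so $\gamma$ converges. Let $S'$ be its Zariski closure, with $G$ and $\Dch$ as in \ref{sss-shimura}. The period map of $S'$ has generic rank $\dim S'$, so it suffices to show that $\dim S'\geq\dim\Dch$.

Let $\lambda_1,\dots,\lambda_l$ be a $\mathbb{Z}$-basis of the group generated by the eigenvalues of $N$. Let $S''$ be the Zariski closure of the curve $(\gamma(s),e^{\lambda_1s},\dots,e^{\lambda_ls})$ in $S'\times\mathbb{G}_m^l$, and let $y_1,\dots,y_l$ be the coordinates on the torus. We move to a general point of the curve and replace $S''$ by a finite \'etale cover of a smooth open subset, so that the algebraic monodromy group of the family on $S''$ is $G$.

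On $S''$, consider the Gauss--Manin connection together with the equations for $\log y_1,\dots,\log y_l$. The singularities are regular, so the Galois group $\mathcal{G}\subset G\times\mathbb{G}_a^l$ is the Zariski closure of the monodromy. It surjects onto $G$. It also surjects onto $\mathbb{G}_a^l$. Otherwise a nontrivial monomial in the $y_j$ would have a single-valued logarithm on $S''$ and so would be constant, contrary to the independence of the $\lambda_j$. As $G$ is semisimple, $\mathcal{G}=G\times\mathbb{G}_a^l$. A Zariski dense Lie subalgebra of $\mathrm{Lie}\,\mathcal{G}$ contains the derived algebra $\mathrm{Lie}\,G$ and surjects onto $\CC^l$, so $\mathcal{G}$ is sparse.

Let $\mathcal{V}$ be the Zariski closure of the horizontal lift of our curve. The Ax--Schanuel theorem gives
$$\dim\mathcal{V}\geq\dim G+l+1.$$
Along the lift, the $y_j$, their logarithms, and, by (\ref{eq-exc}), the coordinates of $\pi(\gamma(s))$ all lie in $\CC(s,e^{\lambda_1s},\dots,e^{\lambda_ls})$. This field has transcendence degree at most $l+1$. Over a given point of $S''$, the $G$-frames in which the Hodge filtration is a given point of $\Dch$ form a variety of dimension $\dim G-\dim\Dch$. Hence
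$$\dim\mathcal{V}\leq\dim S'+(l+1)+(\dim G-\dim\Dch).$$
The two inequalities give $\dim S'\geq\dim\Dch$.
\end{proof}

\section{Fields of definition and fibers of the period map}\label{sec-main}
We now return to the family $X\to S$ of the introduction and collect the results.

\subsection{The main theorem}

\begin{theo}\label{thm-main}
For every $s\in S(k)$ there is a constant $c$ such that
$$[K(x):K(V_x)]\leq c$$
for all $x\in S(\OO_{\KB})$ that reduce to $s$ and do not lie in $\mathrm{Sh}$. If $S$ has relative dimension one, then $c$ can be chosen independently of $s$.
\end{theo}

\begin{proof}
By Proposition~\ref{prop-shimura}, such points are not exceptional. We apply Proposition~\ref{prop-bound} to the residue disc of $s$ or, for a curve, to each of the finitely many charts.
\end{proof}

\begin{coro}\label{cor-fiber}
Let $\DD$ be a residue disc and let $y$ be a flag in $D\otimes_K\KB$. Then only finitely many points of $\DD$ outside $\mathrm{Sh}$ have period $y$.
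\end{coro}

\begin{proof}
Such a point $x$ is not exceptional, so it is an isolated point of the analytic space $\pi^{-1}(y)$. In particular it is algebraic. By Theorem~\ref{thm-main}, its degree over $K$ is at most $e=c\,[K(y):K]$. So $x$ lies in the closed polydisc where $v(t_j)\geq1/e$ for all $j$. The part of $\pi^{-1}(y)$ in this polydisc is affinoid and has finitely many isolated points.
\end{proof}

We say that $x$ has \emph{formal complex multiplication} if an open subgroup of $G_{K(x)}$ commutes with an \'etale $\QP$-subalgebra of $\End(V_x)$ of dimension $\dim V_x$.

\begin{coro}\label{cor-cm}
Let $S_{\KB}$ be an irreducible curve that is not of Shimura type. Then the points of $S(\OO_{\KB})$ with formal complex multiplication have bounded degree over $K$.
\end{coro}

\begin{proof}
Let $E$ be the \'etale algebra and $r=\dim V_x$. Then $\mathrm{D_{cris}}(V_x)$ is free of rank one over $E\otimes K$, and each step of its filtration is a sum of eigenlines for $E$. Hence $[K(V_x):K]\leq r!$, and Theorem~\ref{thm-main} applies.
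\end{proof}

\begin{coro}\label{cor-open}
Suppose that $S_\CC$ is irreducible and not of Shimura type, that its period map is generically an immersion, and that its generic derived Mumford--Tate group is almost simple over $\mathbb{Q}$. Then Theorem~\ref{thm-main} and Corollary~\ref{cor-fiber} hold with $\mathrm{Sh}$ replaced by a proper Zariski closed subset of $S_\CC$.
\end{coro}

\begin{proof}
Both proofs used only that the points are not exceptional. Condition (\ref{eq-exc}) makes sense at every complex point, so it suffices to show that the points satisfying it are not Zariski dense. We restrict to the open set where the period map is an immersion. Consider the pairs $(x,N)$ with $N\in\End(H_x)$ not preserving $\Fil_x$. The condition that $\exp(sN)\Fil_x$ lie in the formal image of $\pi_x$ up to a given order is Zariski closed. So is the conjunction of these conditions, and therefore the exceptional points form a constructible set.

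If this set were dense, it would contain a Hodge generic point. By the proof of Proposition~\ref{prop-shimura}, that point lies on a subvariety $S'$ with $\dim S'=\dim\Dch>0$. The connected monodromy group of $S'$ is nontrivial and normal in the generic derived Mumford--Tate group of $S_\CC$, so it equals that group. Thus $S'$ and $S_\CC$ have the same $\Dch$, and $S_\CC$ is of Shimura type. This is a contradiction.
\end{proof}

\begin{exam}
Let $p\neq5$, and consider $H^3$ of the Dwork pencil
$$x_0^5+\dots+x_4^5=5\psi\,x_0\cdots x_4$$
over $W[\psi,(\psi^5-1)^{-1}]$. The variation has a summand with Hodge numbers $(1,1,1,1)$ whose monodromy is Zariski dense in $\mathrm{Sp}_4$ by~\cite{BH}. So $\dim\Dch\geq4$, and $\mathrm{Sh}$ is empty. Hence $[K(\psi):K(V_\psi)]$ is bounded as $\psi$ runs over all elements of $\OO_{\KB}$ with $\psi^5-1$ a unit. On every residue disc, the period map has finite fibers over algebraic points.
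\end{exam}

\begin{exam}
Corollary~\ref{cor-open} applies to $H^1$ of the universal curve of genus $g\geq4$ with a level structure of level at least $3$ and prime to $p$. Indeed, the derived group is $\mathrm{Sp}_{2g}$, and $3g-3<g(g+1)/2$.
\end{exam}

\subsection{Some remarks}
\subsubsection{} The set $\mathrm{Sh}$ cannot be left out of the statements. On a modular curve, an ordinary point whose Serre--Tate parameter is a primitive $p^m$-th root of unity has $K(V_x)=K$ and $[K(x):K]=p^{m-1}(p-1)$.

\subsubsection{} Up to and including Proposition~\ref{prop-bound}, the family enters only through (\ref{eq-comp}). That proposition therefore holds for every $\ZP$-local system on a chart that is associated with a filtered convergent $F$-isocrystal.

\subsubsection{} The proof gives no explicit value for $c$. When $S$ has relative dimension at least two, we do not know whether $c$ can be chosen independently of $s$, since Chevalley's lemma in the proof of Proposition~\ref{prop-tube} requires a complete local ring.

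\end{document}
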